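# Simple modules and blocks of reductive Lie algebras in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak g$ be the Lie algebra of a connected reductive group in characteristic $p>0$, and let $\chi\in\mathfrak g^*$ be nilpotent. We prove that the block of the reduced enveloping algebra $U_\chi(\mathfrak g)$ attached to a weight $\lambda$ has exactly $\dim H^*(\mathcal B_\chi)^{W_\lambda}$ simple modules. Here $\mathcal B_\chi$ is the Springer fibre for the dual space $\mathfrak g^*$. There is no restriction on $p$. This extends to bad primes the count conjectured by Lusztig and proved by Bezrukavnikov, Mirković and Rumynin for $p$ above the Coxeter number. We also settle the remaining cases of Humphreys' conjecture on blocks, and prove versions of both results for arbitrary $\chi$.

## 1. Introduction

Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic $p>0$, with Lie algebra $\mathfrak g$, maximal torus $T$ and Weyl group $W$. Put $U=U(\mathfrak g)$. Every simple $\mathfrak g$-module is a module over exactly one of the algebras
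$$U_\chi=U/(x^p-x^{[p]}-\chi(x)^p:\ x\in\mathfrak g),\qquad \chi\in\mathfrak g^*.$$
We determine the blocks of $U_\chi$ and the number of simple modules in each.

The form $\chi$ is *nilpotent* if it vanishes on the Lie algebra of some Borel subgroup. These Borel subgroups then form the Springer fibre $\mathcal B_\chi$. Put $\Lambda=X^*(T)/pX^*(T)$. Let $W_\lambda$ be the full stabiliser of $\lambda\in\Lambda$ for the dot action $w\cdot\lambda=w\lambda+(w\rho-\rho)$. We write $H^*(Y)$ for cohomology with coefficients in $\mathbb Q_\ell$, $\ell\ne p$, and we trivialise Tate twists.

### Previous results

*Simple modules.* Lusztig [L] conjectured that a regular block of $U_\chi$ has $\dim H^*(\mathcal B_\chi)$ simple modules. Bezrukavnikov, Mirković and Rumynin proved this when $p$ exceeds the Coxeter number [BMR1]. In [BMR2] they described singular blocks by coherent sheaves near parabolic Springer fibres, under hypotheses that exclude bad primes. Their localisation theorem requires $W_\lambda$ to be parabolic. This fails in bad characteristic, for instance for $G_2$ with $p=2$ or $3$. It also fails for $SL_p$.

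*Blocks.* Humphreys [H, §18] conjectured that for nilpotent $\chi$ the blocks correspond to the $W$-orbits in $\Lambda$. Brown and Gordon [BG] proved this under the standard hypotheses for odd $p$. Gordon included $p=2$ under the same hypotheses, and Braun treated $\mathfrak{sl}_n$ with $p\mid n$; see [W] for this history. Westaway [W] proved the conjecture when the derived group is simply connected and $\mathfrak g\cong\mathfrak g^*$ as $G$-modules, and for $G_2$ with $p=3$. Among simple types, these results leave $B,C,D,F_4,E_7$ with $p=2$, and $E_6$ with $p=3$.

### New results

The Springer action of $W$ on $H^*(\mathcal B_\chi)$ is recalled in §2 and §6. It is normalised to be trivial on $H^0$. Let $A_G(\chi)$ be the component group of the stabiliser $G_\chi$.

**Theorem 1.** *Let $p$ be any prime, and let $\chi\in\mathfrak g^*$ be nilpotent.*

(a) *The blocks of $U_\chi$ are in bijection with the dot orbits of $W$ in $\Lambda$. If $\chi$ vanishes on the positive Borel subalgebra, the block attached to $W\cdot\lambda$ contains the baby Verma module of highest weight $\lambda$.*

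(b) *Let $\operatorname{Irr}(\chi,\lambda)$ be the set of simple modules in this block. There is an isomorphism of $A_G(\chi)$-modules*
$$\mathbb Q_\ell[\operatorname{Irr}(\chi,\lambda)]\;\cong\;H^*(\mathcal B_\chi)^{W_\lambda}.$$

(c) *$H^i(\mathcal B_\chi)^{W_\lambda}=0$ for odd $i$.*

*Consequently,*
$$|\operatorname{Irr}U_\chi|=\frac1{|W|}\sum_{w\in W}|\Lambda^w|\sum_i(-1)^i\operatorname{tr}\bigl(w,H^i(\mathcal B_\chi)\bigr).\tag{1}$$

Part (a) is new in the cases left open above. Part (b) is new as a general theorem at every bad prime; no novelty is claimed for the count in the range of [BMR1, BMR2]. Theorem 2 in §3 treats every $\chi\in\mathfrak g^*$. That is a further extension, because the usual reduction to nilpotent $\chi$ through a Levi subalgebra is not generally available at bad primes.

### Method

We take from Xue [X1, X2] the idea of doing Springer theory directly on $\mathfrak g^*$, without identifying it with $\mathfrak g$. The Grothendieck map over $\mathfrak g^*$ is small even in bad characteristic. So an endomorphism of its direct image sheaf is determined on the regular semisimple locus.

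We apply this to the operator "take global sections, then localise". We show that, suitably normalised, it induces a projector on cohomology whose rank is the number of simple modules. Smallness identifies the leading term of this projector with averaging over $W$. No equivalence of categories and no classification of orbits is needed.

The Azumaya algebra we use comes from [BMR1]. The use of a decomposition of the diagonal to control the cohomology of a fibre is in the spirit of Kaledin [K].

## 2. Springer theory on $\mathfrak g^*$

In §§2–5 we assume that the derived group of $G$ is simply connected. Then $h_\alpha=[e_\alpha,e_{-\alpha}]\ne0$ for every root $\alpha$, where the $e_\alpha$ are Chevalley root vectors.

Fix a Borel subgroup $B\supset T$, with unipotent radical $B_u$ and Lie algebra $\mathfrak b=\mathfrak t\oplus\mathfrak n$. The *positive* roots are the weights of $\mathfrak g/\mathfrak b$. Let $N$ be their number, $r=\dim T$, and $d=\dim G=2N+r$. Let $\mathcal B$ be the variety of Borel subgroups. For $B'\in\mathcal B$ we identify $\mathfrak b'/\mathfrak n'$ with $\mathfrak t$ in the canonical way. We regard elements of $\mathfrak t^*$ as forms on $\mathfrak g$ that vanish on the root spaces.

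Put
$$\tilde{\mathfrak g}=\{(B',\chi)\in\mathcal B\times\mathfrak g^*:\chi(\mathfrak n')=0\}.$$
There is a proper projection $\varphi:\tilde{\mathfrak g}\to\mathfrak g^*$, and a map $\tilde{\mathfrak g}\to\mathfrak t^*$ given by restriction to $\mathfrak b'/\mathfrak n'$. Let $\mathfrak t^*_{\rm reg}$ be the set of $\xi$ with all $\xi(h_\alpha)\ne0$, and let $\mathfrak g^*_{\rm rs}=G\,\mathfrak t^*_{\rm reg}$.

The next lemma is known [KW, X2]. We include the proof to show that it needs no condition on $p$.

**Lemma 2.1.** *The set $\mathfrak g^*_{\rm rs}$ is open and dense. Over it, $\varphi$ is the étale Galois $W$-cover $G/T\times\mathfrak t^*_{\rm reg}\to\mathfrak g^*_{\rm rs}$. The variety $\tilde{\mathfrak g}\times_{\mathfrak g^*}\tilde{\mathfrak g}$ has dimension $d$, and its part over the complement of $\mathfrak g^*_{\rm rs}$ has smaller dimension.*

*Proof.* For $\xi\in\mathfrak t^*_{\rm reg}$, the orbit map $B_u\to\xi+\mathfrak b^\perp$ has bijective differential. Its image is therefore open, and it is closed because $B_u$ is unipotent. The stabiliser is finite and normalised by $T$, hence trivial. So this map is an isomorphism, and the preimage of $\mathfrak t^*_{\rm reg}$ in $\tilde{\mathfrak g}$ is $G/T\times\mathfrak t^*_{\rm reg}$.

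Any two Borel subgroups share a maximal torus. Hence two points in a fibre of $\varphi$ have $W$-conjugate images in $\mathfrak t^*$, and the above preimage is a union of fibres. On it, $\varphi$ has bijective differential. Its fibres are free $W$-orbits, because $G_\xi^\circ=T$. This proves the first two assertions.

The triples $(B',B'',\chi)$ with $B',B''$ in relative position $w$ form a vector bundle of rank $d-N-l(w)$ over a $G$-orbit of dimension $N+l(w)$. This piece is irreducible of dimension $d$, and it meets the preimage of $\mathfrak g^*_{\rm rs}$. ∎

We use Frobenius to identify the closed points and the $\ell$-adic cohomology of a variety $Y$ with those of its twist $Y^{(1)}$. The $p$-centre $\mathfrak Z_p\subset U$ has spectrum $S=\mathfrak g^{*(1)}$. Write $\mathfrak m_\chi\subset\mathfrak Z_p$ for the maximal ideal defining $U_\chi$.

The Artin–Schreier map $\mathfrak t^*\to\mathfrak t^{*(1)}$, dual to $h\mapsto h^p-h^{[p]}$, is an étale Galois cover with group $\Lambda$. Put
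$$X=\tilde{\mathfrak g}^{(1)}\times_{\mathfrak t^{*(1)}}\mathfrak t^*,\qquad \pi:X\to S,\qquad \Sigma=X\times_SX.$$
A closed point of $X$ is a triple $(B',\chi,\lambda)$ with
$$\chi(\mathfrak n')=0,\qquad \lambda(h)^p-\lambda(h^{[p]})=\chi(h)^p\quad(h\in\mathfrak b'/\mathfrak n').$$
The variety $X$ is an affine-space bundle over $\mathcal B^{(1)}\times\mathfrak t^*$. So it is smooth and irreducible of dimension $d$. The map $\pi$ is projective. By Lemma 2.1, $\dim\Sigma=d$ and $\pi$ is small.

The subscript "rs" denotes restriction over $S_{\rm rs}=\mathfrak g_{\rm rs}^{*(1)}$. The map $X_{\rm rs}\to S_{\rm rs}$ is an étale Galois cover of affine varieties with group $\Gamma=\Lambda\rtimes W$. Here $\Lambda$ translates $\lambda$, and
$$w(gB,\,g\xi,\,\lambda)=(gw^{-1}B,\,g\xi,\,w\cdot\lambda)\qquad(\xi\in\mathfrak t^*_{\rm reg}),$$
where $\mathcal B$ is identified with $G/B$. This action is free even if $W$ does not act faithfully on $\mathfrak t^*$.

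Let $X\xrightarrow{\bar\pi}\bar X\to S$ be the Stein factorisation. Then $\bar X=\operatorname{Spec}\mathcal O(X)$ is the normalisation of $S$ in $k(X)$. Thus $\Gamma$ acts on $\bar X$ with quotient $S$, and the map $\bar X\to\mathfrak t^*$ is equivariant.

Since $\bar\pi$ is small and birational, $R\bar\pi_*\mathbb Q_\ell[d]$ is the intersection complex of $\bar X$. It is therefore $\Gamma$-equivariant. Let
$$F=\pi^{-1}(\chi)$$
be the scheme-theoretic fibre. We obtain an action of $\Gamma$ on $R\pi_*\mathbb Q_\ell$ and on its stalk $H^*(F)$. The action on $H^*(F)$ commutes with $G_\chi$. It permutes the cohomologies of the connected components of $F$ according to the transitive action of $\Gamma$ on $\pi_0(F)\subset\bar X$.

Moreover, $R\pi_*\mathbb Q_\ell[d]$ is the intermediate extension of its restriction to $S_{\rm rs}$. Hence:
$$\text{an endomorphism of }R\pi_*\mathbb Q_\ell\text{ is determined by its restriction to }S_{\rm rs}.\tag{2}$$
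The $\Lambda$-invariant part of $R\pi_*\mathbb Q_\ell$ is $R\varphi_*\mathbb Q_\ell$. The action of $W=\Gamma/\Lambda$ on it is the Springer action used in [X1, X2].

**Lemma 2.2.** *Let $\chi$ be nilpotent. Then $\mathcal B_\chi$ is connected, and the connected components of $F$ are the sets $\mathcal B_\chi\times\{\lambda\}$, $\lambda\in\Lambda$. There is a graded, $G_\chi$-equivariant isomorphism*
$$H^*(\mathcal B_\chi\times W\!\cdot\!\lambda)^W\cong H^*(\mathcal B_\chi)^{W_\lambda}.$$

*Proof.* The images in $\mathfrak t^*$ of the points of $\varphi^{-1}(\chi)$ are $W$-conjugate, so they are all zero. Thus $F=\mathcal B_\chi\times\Lambda$ as a topological space.

Suppose first that $\chi(\mathfrak b)=0$ and $\chi(e_\alpha)\neq0$ for all simple $\alpha$. These conditions are $B$-stable. For $w\ne1$, the space $w\mathfrak n$ contains $e_\alpha$ for some simple $\alpha$. The Bruhat decomposition therefore gives $\mathcal B_\chi=\{B\}$.

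Let $X_0\subset X$ and $\bar X_0\subset\bar X$ be the preimages of $0\in\mathfrak t^*$, and let $\Gamma_0\subset\Gamma$ be the stabiliser of $0$. The set $X_0$ is irreducible, hence so is $\bar X_0$. The nonempty fibres of $\bar X_0\to S$ are $\Gamma_0$-orbits. By the previous paragraph, $\Gamma_0$ fixes a dense set of points of $\bar X_0$. It therefore fixes every point. So $\mathcal B_\chi\times\{0\}$ is connected for every nilpotent $\chi$.

Finally, restriction identifies $H^*(\mathcal B_\chi\times W\cdot\lambda)^W$ with $H^*(\mathcal B_\chi\times\{\lambda\})^{W_\lambda}$. The restriction map
$$H^*(\mathcal B_\chi)=H^*(F)^\Lambda\longrightarrow H^*(\mathcal B_\chi\times\{\lambda\})$$
is a $W_\lambda$-equivariant isomorphism. ∎

## 3. Differential operators, the centre, and blocks

Let $\mathfrak n^\circ\subset\mathcal O_{\mathcal B}\otimes\mathfrak g$ be the bundle with fibre $\mathfrak n'$ at $B'$. Let $U^\circ=\mathcal O_{\mathcal B}\otimes U$ be the smash product, and put $\tilde D=U^\circ/\mathfrak n^\circ U^\circ$. This is the sheaf of $T$-invariant crystalline differential operators on the torsor $G/B_u\to\mathcal B$.

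We use the following result of [BMR1, §§2.2–2.3]. It is proved there for any torus torsor over a smooth variety, with no condition on $p$.

> The sheaf $\tilde D$ is the direct image, under the affine map $X\to\mathcal B^{(1)}$, of an Azumaya algebra $\mathcal D$ of rank $p^{2N}$ on $X$.

The natural map $U\to H^0(X,\mathcal D)$ is $G$-equivariant. It restricts to $\pi^*$ on $\mathfrak Z_p$, because the action of $\mathfrak g$ on $G/B_u$ respects $p$-th powers.

The fibre of the left $\mathcal O_{\mathcal B}$-module $\tilde D$ at $B'$ is $U/\mathfrak n'U$. Reducing it at a point $x=(B',\chi,\lambda)$ gives the right baby Verma module
$$\Delta(x)=k_\lambda\otimes_{U_\chi(\mathfrak b')}U_\chi .$$
This has dimension $p^N$, so it is the simple right module of the fibre $\mathcal D(x)\cong\operatorname{Mat}_{p^N}(k)$.

Now let $\chi\in\mathfrak g^*$ be arbitrary. Let $L_1,\dots,L_n$ be the simple $U_\chi$-modules. Choose primitive idempotents $e_i\in U_\chi$ with $\dim e_iL_j=\delta_{ij}$. The algebra $U_\chi$ acts on $\mathcal D|_F$ by left multiplication. Define
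$$V_i=e_i\,\mathcal D|_F,\qquad \beta_i=\frac1{|W|}\sum_{w\in W}w\operatorname{ch}(V_i)\in H^{\rm even}(F)^W.$$
The vector bundle $V_i=e_iU_\chi\otimes_{U_\chi}\mathcal D|_F$ depends, up to isomorphism, only on $L_i$.

**Theorem 2.** *Let $p$ and $\chi\in\mathfrak g^*$ be arbitrary.*

(a) *The centre $\mathfrak Z$ of $U$ is isomorphic to $\mathcal O(X)^W$. The blocks of $U_\chi$ correspond to the $W$-orbits on $\pi_0(F)$. For a block $b$, let $F_b$ be the union of the components in its orbit.*

(b) *The classes $\beta_i$ with $L_i$ in $b$ form a basis of $H^*(F_b)^W$. The group $G_\chi$ permutes the $\beta_i$ as it permutes the $L_i$.*

We begin with the regular semisimple case, by the classical rank-one calculation.

**Lemma 3.1.** *Let $\chi\in\mathfrak g^*_{\rm rs}$. Then $U_\chi$ is semisimple, and its simple right modules are the $\Delta(x)$, $x\in F$. We have $\Delta(x)\cong\Delta(y)$ if and only if $y\in Wx$.*

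*Proof.* By $G$-equivariance, take $x=(B,\xi,\lambda)$ with $\xi\in\mathfrak t^*_{\rm reg}$. Let $v$ be the standard generator of $\Delta(x)$, and let $\alpha$ be a simple root with reflection $s$. The vector $v'=ve_\alpha^{p-1}$ is killed by $s\mathfrak n$ and has weight $\lambda+\alpha=s(s\cdot\lambda)$. It defines a map $\Delta(sx)\to\Delta(x)$.

We have
$$ve_\alpha^je_{-\alpha}=j\,(\lambda(h_\alpha)-j+1)\,ve_\alpha^{j-1}.$$
Also $\lambda(h_\alpha)\notin\mathbb F_p$, since $\xi(h_\alpha)\ne0$. Hence $v'$ generates $\Delta(x)$, and the map is an isomorphism. It follows that $\Delta(wx)\cong\Delta(x)$ for all $w\in W$ and $x\in X_{\rm rs}$.

Taking $w$ to be the longest element shows that $\Delta(B,\xi,\lambda)$ is free of rank one over the restricted enveloping algebra of $\mathfrak n$. Its space of $\mathfrak n$-invariants is therefore one-dimensional, and equals $kv$. Every nonzero submodule contains a nonzero $\mathfrak n$-invariant. So the module is simple, and it determines $\lambda$.

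This gives $p^r$ non-isomorphic simple modules of dimension $p^N$, one for each $W$-orbit in $F$. Since $\dim U_\chi=p^{2N+r}$, the lemma follows. ∎

In particular, $U_{\rm rs}=U\otimes_{\mathfrak Z_p}\mathcal O(S_{\rm rs})$ is a separable $\mathcal O(S_{\rm rs})$-algebra: it is finite and free, and its closed fibres are semisimple.

*Proof of Theorem 2(a).* By Lemma 3.1 and Schur's lemma, the image of $z\in\mathfrak Z$ in the vector bundle $\mathcal D/\mathcal O_X$ vanishes at every closed point of $X_{\rm rs}$. So $z$ defines a function on $X$, and this function is $W$-invariant by the same lemma. We obtain a finite $S$-morphism
$$\bar X/W\longrightarrow\operatorname{Spec}\mathfrak Z .$$

Over $S_{\rm rs}$ both sides are finite étale covers, and the morphism is bijective on closed points by Lemma 3.1. It is thus an isomorphism there. The ring $\mathfrak Z$ is an integrally closed domain by Zassenhaus's theorem [Z]. So the morphism is an isomorphism everywhere.

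By Müller's theorem [M], in the form given in [BG, §2], the blocks of $U/\mathfrak m_\chi U$ correspond to the maximal ideals of $\mathfrak Z$ over $\mathfrak m_\chi$. These are the $W$-orbits on $\pi_0(F)$. ∎

## 4. Two identities in K-theory

Let $E$ be a vector bundle on a $k$-scheme $Y$, with an $\mathcal O_Y$-linear left action of $U$. Define a complex on $X\times Y$ by
$$\mathcal K(E)=\mathcal D\otimes^L_UE.$$
It is represented by the Chevalley–Eilenberg complex with terms $(\mathcal D\boxtimes E)\otimes\bigwedge^q\mathfrak g$. Thus it is a bounded complex of vector bundles, and its formation commutes with base change in $Y$.

An element of $\mathfrak Z_p$ acts on the homology of $\mathcal K(E)$ in the same way through either factor. This has two consequences.

* The complex $\mathcal K(\mathcal D)$ on $X\times X$ is acyclic outside $\Sigma$.
* If $M$ is a finite-dimensional $U_\chi$-module, the homology sheaves $\mathcal H_q(M)$ of the complex $\mathcal K(M)$ on $X$ are coherent left $\mathcal D|_F$-modules.

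The first identity replaces the localisation theorem.

**Proposition 4.1.** *In the Grothendieck group of finite-dimensional $\mathfrak g$-modules,*
$$\sum_{q,s}(-1)^{q+s}\,[H^s(F,\mathcal H_q(M))]=|W|\,[M].$$

*Proof.* Consider the fibrewise Chevalley–Eilenberg complex $\bigwedge^\bullet\mathfrak n^\circ\otimes_kU$ on $\mathcal B$. A local section of $G\to\mathcal B$ identifies it with $\mathcal O_{\mathcal B}\otimes(\bigwedge^\bullet\mathfrak n\otimes U)$. Since $U$ is free over $U(\mathfrak n)$, it is a resolution of $\tilde D$ by flat right $U$-modules.

Let $\mathfrak g$ act on this complex diagonally, through the $G$-equivariant structure on $\mathfrak n^\circ$ and by left multiplication on $U$. This action commutes with the differential. On $\tilde D$ it induces left multiplication.

Tensoring with $M$ over $U$ gives the complex $\bigwedge^\bullet\mathfrak n^\circ\otimes_kM$ of sheaves of $\mathfrak g$-modules. Its homology sheaves are the direct images of the $\mathcal H_q(M)$ under the affine map $X\to\mathcal B^{(1)}$. By the two hypercohomology spectral sequences, the sum in the statement equals
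$$\sum_{q,s}(-1)^{q+s}\,\bigl[H^s(\mathcal B,\textstyle\bigwedge^q\mathfrak n^\circ)\otimes M\bigr].$$

Weyl's formula for Euler characteristics holds in every characteristic [J, II.5]. It shows that the virtual $G$-module $\sum(-1)^{q+s}H^s(\mathcal B,\bigwedge^q\mathfrak n^\circ)$ has character
$$\sum_{w\in W}w\left(\frac{\prod_{\alpha>0}(1-e^{-\alpha})}{\prod_{\alpha>0}(1-e^{-\alpha})}\right)=|W|.$$
Its class is therefore $|W|$ times that of the trivial module. ∎

For a closed subset $Z\subset Y$, let $K_0(Y\text{ on }Z)$ be the Grothendieck group of perfect complexes acyclic outside $Z$. The second identity is a decomposition of the diagonal.

**Proposition 4.2.** *In $K_0(X\times F\text{ on }F\times F)\otimes\mathbb Q$,*
$$[\mathcal K(\mathcal D)|_{X\times F}]=\sum_{i=1}^n[\mathcal K(L_i)\boxtimes V_i].$$

*Proof.* Let $R$ be an associative $\mathbb F_p$-algebra with central elements $z_1,\dots,z_m$. Write $K(R;z_1,\dots,z_m)$ for the nonconnective K-theory of the perfect complexes that become acyclic after inverting any one $z_j$. We claim that for a nilpotent two-sided ideal $I$,
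$$K_*(R;z_1,\dots,z_m)\otimes\mathbb Q\;\xrightarrow{\ \sim\ }\;K_*(R/I;z_1,\dots,z_m)\otimes\mathbb Q.\tag{3}$$

For $m=0$ this is Weibel's theorem that the relative groups $K_*(R,I)$ are $p$-primary torsion; see [GH, Introduction and Theorem A]. For $m>0$, the derived categories with these support conditions are compactly generated by Koszul complexes. The Thomason–Neeman localisation theorem [N, S] therefore gives a fibre sequence
$$K(R;z_1,\dots,z_m)\to K(R;z_1,\dots,z_{m-1})\to K(R[z_m^{-1}];z_1,\dots,z_{m-1}).$$
Now (3) follows by induction and the five lemma.

Put $A=U_\chi$ and let $J$ be its radical. Apply (3) to $R=U\otimes_kA^{\rm op}$ and $I=U\otimes J$, taking for the $z_j$ generators of $\mathfrak m_\chi$ in the first factor.

A finite-dimensional $(U,A)$-bimodule $M$ that is projective over $A$ is perfect over $R$, by the resolution $U\otimes\bigwedge^\bullet\mathfrak g\otimes M$. Its derived reduction modulo $I$ is $M/MJ$. Both $A$ and $\bigoplus_iL_i\otimes e_iA$ are such bimodules, and both are killed by $\mathfrak m_\chi$. Both reduce to $A/J=\bigoplus_iL_i\otimes L_i^*$. By (3),
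$$[A]=\sum_i[L_i\otimes e_iA]\quad\text{in }K_0(R;z_1,\dots,z_m)\otimes\mathbb Q.$$

The bundle $\mathcal D\boxtimes\mathcal D|_F$ is a right $R$-module, through the right action of $U$ on the first factor and the left action of $A$ on the second. The functor $(\mathcal D\boxtimes\mathcal D|_F)\otimes^L_R-$ sends perfect complexes with our support condition to perfect complexes acyclic outside $F\times F$. It sends $A$ to $\mathcal K(\mathcal D)|_{X\times F}$, and it sends $L_i\otimes e_iA$ to $\mathcal K(L_i)\boxtimes V_i$. ∎

## 5. Proof of Theorem 2(b)

### Standard tools

For a quasi-projective scheme $Y$ and a closed subscheme $Z$, there is an additive *local Chern character*
$$\operatorname{ch}^Z:K_0(Y\text{ on }Z)\to H^{\rm even}_Z(Y).$$
See [I] and [F, Chapter 18], and [O] for the $\ell$-adic form. If $Y$ is smooth and $Z$ is projective, cup product and trace give a pairing $\langle\ ,\ \rangle:H^*(Z)\times H^*_Z(Y)\to\mathbb Q_\ell$. We use three properties.

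**(C1)** The map $\operatorname{ch}^Z$ commutes with pullback. For a vector bundle $V$ on $Y$, we have $\operatorname{ch}^Z(V\otimes E)=\operatorname{ch}(V)\operatorname{ch}^Z(E)$.

**(C2)** If $Y$ and $Z$ are smooth and connected, and $E$ is a vector bundle of rank $m$ on $Z$, then $\operatorname{ch}^Z(E)=m[Z]+\text{terms of higher degree}$.

**(C3)** (Riemann–Roch.) If $Y$ is smooth, $Z$ is projective, $\mathcal H$ is coherent on $Z$, and $v\in K^0(Z)\otimes\mathbb Q$, then
$$\operatorname{eu}(Z,v\cdot[\mathcal H])=\langle\operatorname{ch}(v)\operatorname{td}(Y),\operatorname{ch}^Z(\mathcal H)\rangle .$$
Here $K^0$ is the Grothendieck ring of vector bundles and $\operatorname{eu}$ is the coherent Euler characteristic.

We also use cohomological correspondences. Since $X$ is smooth and $\pi$ is proper, duality and proper base change give
$$H^{2d+j}_\Sigma(X\times X)=\operatorname{Hom}(R\pi_*\mathbb Q_\ell,R\pi_*\mathbb Q_\ell[j]),$$
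compatibly with restriction to open subsets of $S$; compare [CG, §8.6]. A class $c$ acts by pullback from the first factor, cup product with $c$, and trace along the second projection. These operations commute with base change. So if
$$c|_{X\times F}=\sum_i u_i\times v_i\in H^*_F(X)\otimes H^*(F),$$
then $c$ acts on the stalk $H^*(F)$ by
$$a\longmapsto\sum_i\langle a,u_i\rangle\, v_i.\tag{4}$$

### Step 1: an operator and its leading term

Put
$$c=\operatorname{ch}^\Sigma\mathcal K(\mathcal D),\qquad u_i=\operatorname{ch}^F\mathcal K(L_i),\qquad v_i=\operatorname{ch}(V_i).$$
Let $C$ be the operator on $H^*(F)$ defined by $c$. By Proposition 4.2 and (C1), it is given by (4) with these $u_i$ and $v_i$.

Since $\Sigma$ has codimension $d$ in $X\times X$, the class $c$ has no component of degree below $2d$. Its component of degree $2d$ defines an endomorphism $c_0$ of $R\pi_*\mathbb Q_\ell$. Its other components strictly raise degree on $H^*(F)$. We claim that
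$$c_0=p^{2N}\sum_{w\in W}w.\tag{5}$$

By (2), it suffices to check this over $S_{\rm rs}$. The module $H^0(X_{\rm rs},\mathcal D)$ is projective over $\mathcal O(S_{\rm rs})$. It is therefore projective over the separable algebra $U_{\rm rs}$, and so flat over $U$. Hence on $X_{\rm rs}\times X_{\rm rs}$, the complex $\mathcal K(\mathcal D)$ reduces to the coherent sheaf $\mathcal D\otimes_U\mathcal D$ on $\Sigma_{\rm rs}$. The scheme $\Sigma_{\rm rs}$ is the disjoint union of the graphs of the elements of $\Gamma$, and is smooth.

The fibre of this sheaf at $(x,y)$ is $\mathcal D(x)\otimes_U\mathcal D(y)$. By Lemma 3.1, $\mathcal D(x)$ and $\mathcal D(y)$ are simple factors of the semisimple algebra $U_{\pi(x)}$. They are the same factor exactly when $y\in Wx$. So the sheaf is locally free of rank $p^{2N}$ on the graphs of the elements of $W$, and it is zero on the other graphs. Now (C2) gives (5).

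### Step 2: orthogonality

The class $[\mathcal D|_F]$ is invertible in $K^0(F)\otimes\mathbb Q$, since it equals $p^{2N}$ plus a nilpotent element. Put
$$\theta=\operatorname{td}(X)|_F\cdot\operatorname{ch}(\mathcal D|_F)^{-1}=p^{-2N}+\text{terms of positive degree}.$$
We claim that
$$\langle\theta v_j,u_i\rangle=|W|\,\delta_{ij}.\tag{6}$$

An Azumaya algebra has a *Goldman element* $\tau\in\mathcal D\otimes_{\mathcal O}\mathcal D$. Étale locally it is $\sum_{a,b}E_{ab}\otimes E_{ba}$, an expression invariant under automorphisms of the matrix algebra. It satisfies $\tau^2=1$ and $\tau(x\otimes y)=(y\otimes x)\tau$.

For a coherent left $\mathcal D|_F$-module $\mathcal H$, multiplication by $\tau$ on $\mathcal D|_F\otimes\mathcal H$ therefore gives an isomorphism of $\mathcal O_F$-modules
$$V_j\otimes\mathcal H\cong\mathcal D|_F\otimes e_j\mathcal H.$$
Using (C3), this isomorphism, and Proposition 4.1 in turn, we get
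$$\begin{aligned}
\langle\theta v_j,u_i\rangle
&=\sum_q(-1)^q\operatorname{eu}\bigl(F,[\mathcal D|_F]^{-1}[V_j]\,[\mathcal H_q(L_i)]\bigr)\\
&=\sum_{q,s}(-1)^{q+s}\dim e_jH^s(F,\mathcal H_q(L_i))\\
&=|W|\dim e_jL_i .
\end{aligned}$$
This proves (6).

### Step 3: comparison of two projectors

Define operators on $H^*(F)$ by
$$P(a)=\frac1{|W|}\,C(\theta a)=\frac1{|W|}\sum_i\langle\theta a,u_i\rangle\, v_i,\qquad \varepsilon=\frac1{|W|}\sum_{w\in W}w.$$
By (6), the $v_i$ are linearly independent and $P$ is a projector onto their span. By (5), $P=\varepsilon+Q$, where $Q$ strictly raises degree.

On $\operatorname{im}P$ we have $P\varepsilon=1-PQ$. On $\operatorname{im}\varepsilon$ we have $\varepsilon P=1+\varepsilon Q$. Both are invertible, because $PQ$ and $\varepsilon Q$ strictly raise degree and so are nilpotent. Hence
$$\varepsilon:\operatorname{im}P\longrightarrow H^*(F)^W$$
is an isomorphism. Thus the classes $\beta_i=\varepsilon v_i$ form a basis of $H^*(F)^W$.

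Suppose $L_i$ lies in the block $b$. The corresponding maximal ideal of $\mathfrak Z$ acts nilpotently on $e_iU_\chi$, and hence on $V_i$. So $V_i$ is supported on $F_b$, and $\beta_i\in H^*(F_b)^W$. The basis therefore splits according to blocks.

Finally, $g\in G_\chi$ carries $V_i$ to the bundle attached to the idempotent $g(e_i)$, and $g$ commutes with $\varepsilon$. This gives the asserted equivariance. ∎

## 6. Proof of Theorem 1

Suppose first that the derived group is simply connected. Theorem 2 and Lemma 2.2 give the bijection in (a) and the isomorphism in (b). They also give (c), because the $\beta_i$ lie in even degrees.

It remains to check the labelling in (a). Let $B^+$ be the Borel subgroup opposite to $B$. For $\chi(\mathfrak n^+)=0$ and a compatible weight $\lambda$, put
$$Z_\chi(\lambda)=U_\chi\otimes_{U_\chi(\mathfrak b^+)}k_\lambda.$$
A dot-invariant function $f$ on $\mathfrak t^*$ defines a $G$-invariant element of $\mathcal O(X)^W=\mathfrak Z$. We show that it acts on $Z_\chi(\lambda)$ by $f(\lambda)$.

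If $\chi\in\mathfrak t^*_{\rm reg}$, then $Z_\chi(\lambda)$ is simple by Lemma 3.1, and $\Delta(B,\chi,\lambda)\otimes_UZ_\chi(\lambda)\ne0$. So the claim holds in this case. Conjugating by the unipotent radical of $B^+$ gives it whenever $\chi|_{\mathfrak t}$ is regular. Such pairs $(\chi,\lambda)$ are dense in the irreducible variety of all compatible pairs, so the claim always holds. Since these functions $f$ separate dot orbits, the labelling is as stated.

For general $G$, let $G_{\rm sc}$ be the simply connected cover of the derived group, and put $G'=G_{\rm sc}\rtimes T$. This is a reductive group with simply connected derived group. The kernel of the surjection $G'\to G$ is a central torus; call its Lie algebra $\mathfrak c$. Let $\chi'$ be the pullback of $\chi$. Then $\mathcal B_\chi=\mathcal B_{\chi'}$, and this defines the Springer action for $G$.

The algebra $U_\chi(\mathfrak g)$ is the product of those blocks of $U_{\chi'}(\mathfrak g')$ on which the central toral subalgebra $\mathfrak c$ acts by zero. These are the blocks with $\lambda|_{\mathfrak c}=0$, that is, with $\lambda\in\Lambda$. So (a)–(c) for $G$ follow from (a)–(c) for $G'$.

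Summing (b) over the blocks gives
$$|\operatorname{Irr}U_\chi|=\dim\bigl(H^*(\mathcal B_\chi)\otimes\mathbb Q_\ell[\Lambda]\bigr)^W.$$
By (c), this equals the right side of (1). ∎

## 7. Examples in bad characteristic

Xue's tables [X1] turn Theorem 1 into explicit numbers. We write $E_{i,j}$ for the Weyl group character denoted $\chi_{i,j}$ there. Note that $W_\lambda$ is the ordinary stabiliser of $\lambda+\rho\in\Lambda$.

### Type $G_2$, subregular $\chi$

Here $\mathcal B_\chi$ is a curve and $A_G(\chi)=S_3$. For $p=2$ and $p=3$, [X1] gives the same decomposition as in good characteristic:
$$H^*(\mathcal B_\chi)=\mathbf 1\oplus E_{2,1}\oplus(E_{1,3}\otimes\sigma).$$
Here $E_{2,1}$ is the reflection representation, and $\sigma$ is the two-dimensional irreducible representation of $S_3$. The linear character $E_{1,3}$ is $+1$ on reflections in short roots and $-1$ on reflections in long roots. Taking invariants gives the following table.

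| $p$ | $\lambda+\rho$ | generators of $W_\lambda$ | simple modules |
|---|---|---|---|
| 2 | zero | all reflections | 1 |
| 2 | nonzero | two orthogonal reflections | 1 |
| 3 | zero | all reflections | 1 |
| 3 | a long root | the reflections in short roots | 3 |
| 3 | a short root | one reflection in a long root | 2 |

The three modules in the fourth row are permuted transitively by $S_3$. So $U_\chi$ has $2$ simple modules for $p=2$ and $6$ for $p=3$. For $p\ge5$, formula (1) gives $(p+1)(5p+1)/12$.

### Type $F_4$, $p=2$, $\chi$ in the orbit $F_4(a_2)$

Let $\lambda+\rho$ be a short root. Its orbit in $\Lambda$ is in bijection with the twelve pairs of opposite short roots. The permutation module on these pairs maps onto the symmetric square $E_{1,1}\oplus E_{9,1}$ of the reflection representation. It also maps onto the permutation module $E_{1,1}\oplus E_{2,1}$ of the three orthogonal frames of short roots. Hence
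$$\operatorname{Ind}_{W_\lambda}^W\mathbf 1=E_{1,1}\oplus E_{2,1}\oplus E_{9,1}.$$

The trivial character $E_{1,1}$ occurs once in $H^*(\mathcal B_\chi)$. By [X1], $E_{9,1}$ corresponds to the trivial local system on $F_4(a_2)$, so it also occurs once. The character $E_{2,1}$ corresponds to the orbit $(B_3)_2$, which has smaller dimension, so it does not occur. The block therefore has exactly **two** simple modules.

In characteristic zero, $E_{2,1}$ corresponds instead to the nontrivial local system on $F_4(a_2)$, and the same calculation would give three. So Theorem 1 would be false with complex Springer fibres in place of the Springer fibres for $\mathfrak g^*$ in characteristic $p$.
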